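# Wavelet Riesz bases of the Hardy space: a sharp answer to a question of Seip

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seip asked whether the Hardy space $H^2(\mathbb R)$ has a well-localized wavelet Riesz basis, for instance one generated by a Schwartz function. We show that it does not. If $\int|t||\psi(t)|^2dt<\infty$, then no family of translates and dilates of $\psi$ is a Riesz basis of $H^2(\mathbb R)$. The same holds for finitely many generators and for vector-valued wavelets. The weight $|t|$ is the exact threshold: for every weight $w=o(|t|)$ we construct an orthonormal wavelet of $H^2(\mathbb R)$ with $\int w|\psi|^2<\infty$ and with continuous Fourier transform.

## 1. Introduction

Write $\hat f(\xi)=\int f(t)e^{-2\pi it\xi}dt$. Let $H^2=H^2_+$ and $H^2_-$ be the spaces of $f\in L^2(\mathbb R)$ with $\hat f$ supported in $[0,\infty)$ and $(-\infty,0]$, respectively.

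### The problem and previous results

The space $L^2(\mathbb R)$ has orthonormal wavelets in the Schwartz class, and Meyer asked whether $H^2$ does. Auscher [2] proved that it does not. The corresponding question for Riesz bases was posed by Seip, and it appears in the list of open problems of Bownik and Rzeszotnik [5]:

> Is there a Schwartz function $\psi$ such that $\{2^{j/2}\psi(2^jt-k)\}_{j,k\in\mathbb Z}$ is a Riesz basis of $H^2$?

The best previous results known to me are the following.

* Auscher [2] showed that no orthonormal wavelet of $H^2$ has $|\hat\psi|$ continuous and $|\hat\psi(\xi)|=O(|\xi|^{-1/2-\varepsilon})$ at infinity. He also excluded regular biorthogonal wavelets. The dual of a wavelet Riesz basis need not be a wavelet system, and then his method does not apply; see [5].
* Seip's sampling and interpolation theorems for Bergman spaces [11, 12] exclude Riesz bases for the particular wavelets $\hat\psi(\xi)=\xi^\nu e^{-\xi}\mathbf 1_{\xi>0}$, $\nu>0$.
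* Poorly localized orthonormal wavelets of $H^2$ exist. The basic example is $\hat\psi=\mathbf 1_{[1,2]}$, and others are in [3]. In the basic example, $\int w|\psi|^2$ is finite for $w=|t|^{1-\varepsilon}$, $0<\varepsilon<1$, and infinite for $w=|t|/\log(2+|t|)$.

### New results

Let $\mathbb U=\mathbb R\times(0,\infty)$ be the upper half-plane. For $\lambda=b+ia\in\mathbb U$ put
$$f_\lambda(t)=a^{-1/2}f\big((t-b)/a\big).$$
These operators act componentwise on
$$\mathcal H_{p,q}=(H^2_+)^p\oplus(H^2_-)^q\subset L^2(\mathbb R,\mathbb C^{p+q}).$$
A family $\{f_i\}$ is *Bessel* if its synthesis operator $c\mapsto\sum c_if_i$ is bounded on $\ell^2$. It is a *Riesz basis* if that operator is also invertible.

**Theorem 1.** *Let $p\ne q$, and let $\psi^1,\dots,\psi^L\in\mathcal H_{p,q}$ be nonzero functions with*
$$\int_{\mathbb R}|t|\,|\psi^l(t)|^2\,dt<\infty. \tag{1}$$
*Let $\Lambda_1,\dots,\Lambda_L\subset\mathbb U$ be arbitrary countable sets. Then $\{\psi^l_\lambda:\lambda\in\Lambda_l,\ 1\le l\le L\}$ is not a Riesz basis of $\mathcal H_{p,q}$. More strongly, if this family is Bessel, its synthesis operator is not Fredholm.*

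The case $(p,q)=(1,0)$, $L=1$, $\Lambda_1=\{2^{-j}(k+i)\}$ answers Seip's question in the negative. The theorem assumes no smoothness of $\psi$, no lattice structure, and nothing about the dual basis. Its last assertion shows that a frame of this form has infinite excess, and that a Riesz sequence of this form spans a subspace of infinite codimension.

The condition $p\neq q$ is necessary. Indeed $\mathcal H_{p,p}\cong L^2(\mathbb R)^p$, and one Meyer wavelet in each copy of $L^2(\mathbb R)$ gives an orthonormal basis with Schwartz generators.

Condition (1) is also optimal.

**Theorem 2.** *Let $w\ge0$ be measurable and locally bounded on $\mathbb R$, with $w(t)=o(|t|)$ as $|t|\to\infty$. Then there is $\psi\in H^2$ such that $\{2^{j/2}\psi(2^jt-k)\}_{j,k\in\mathbb Z}$ is an orthonormal basis of $H^2$, $\hat\psi$ is continuous on $\mathbb R$, and $\int w|\psi|^2<\infty$.*

In particular, the decay hypothesis in Auscher's theorem cannot be dropped. His hypotheses and (1) are not comparable. In Section 5 we deduce from Theorem 1 a version with hypotheses of his type, and an application to poly-Bergman spaces.

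### Method and credit

We start from the idea of Abreu [1]. He transfers scalar and vector-valued wavelet systems in the Hardy space to Bergman-type spaces, where products of holomorphic functions yield obstructions. In [1] the generators are Laguerre wavelets, which become reproducing kernels. Here we transfer an arbitrary generator to the Bergman space and use two features of that space: the sub-mean value inequality, and multiplication by $(z-i)/(z+i)$, which has Fredholm index $-1$. From a localized Riesz basis we produce a basis in which this operator is diagonal and unitary up to a Hilbert–Schmidt error. That forces the index to be $0$.

We also use Beurling's technique of weak limits of translates [4]. Lemma 5 is a form of the homogeneous approximation property, studied for wavelets in [8].

Index obstructions to localized bases are familiar for Wannier functions. For example, Ludewig and Thiang [10] treat rapidly decaying orthonormal bases on manifolds of polynomial volume growth. There is also a recent Balian–Low theorem for nilpotent groups [14]. Neither setting includes the affine group, which has exponential growth.

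## 2. The Bergman model

Write $z=x+iy$, and let $A^2$ be the space of holomorphic functions in $L^2(\mathbb U,dA)$, where $dA=dx\,dy$. By the Paley–Wiener theorem for the Bergman space [7], the Bergman transform
$$Bf(z)=\int_0^\infty\sqrt{4\pi\xi}\,\hat f(\xi)e^{2\pi iz\xi}\,d\xi$$
is unitary from $H^2_+$ onto $A^2$. For $f\in H^2_-$ put $Bf=\overline{B\bar f}$. Acting componentwise gives a unitary map
$$B:\mathcal H_{p,q}\to\mathcal A:=(A^2)^p\oplus(\overline{A^2})^q,$$
where $\overline{A^2}$ is the antiholomorphic Bergman space. For $F\in\mathcal A$, the function $|F|^2$ is subharmonic.

A change of variables gives $B(f_\lambda)=(Bf)_\lambda$, where for functions on $\mathbb U$ we put
$$F_{b+ia}(z)=a^{-1}F\big((z-b)/a\big).$$
The product $(b+ia)\cdot z=b+az$ makes $\mathbb U$ a group with identity $i$, and $F\mapsto F_\lambda$ is a strongly continuous unitary representation. For measurable $h\ge0$,
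$$\int_{\mathbb U}h\,|F_\lambda|^2dA=\int_{\mathbb U}h(\lambda\cdot z)|F(z)|^2dA(z). \tag{2}$$

**Lemma 3.** *If $\psi\in\mathcal H_{p,q}$ satisfies (1), then $\Psi=B\psi$ satisfies*
$$\int_{\mathbb U}(1+|z|)\,|\Psi(z)|^2dA(z)<\infty. \tag{3}$$

*Proof.* It suffices to treat $\psi\in H^2_+$. For any $L^2$ function $f$ with values in a Hilbert space, Plancherel's theorem gives
$$\iint_{\mathbb R^2}\frac{\|\hat f(\xi)-\hat f(\eta)\|^2}{(\xi-\eta)^2}\,d\xi\,d\eta=4\pi^2\int|t|\,\|f(t)\|^2dt. \tag{4}$$
Let $E<\infty$ be this quantity for $f=\psi$. Since $\hat\psi$ vanishes on the negative axis, integrating only over $\eta<0<\xi$ shows that
$$I:=\int_0^\infty|\hat\psi(\xi)|^2\,\frac{d\xi}{\xi}\le E.$$
By Plancherel's theorem in $x$, we have $\int y|\Psi|^2dA=I/(4\pi)<\infty$.

For $\xi>0$ let $\kappa_\xi(y)=\sqrt{4\pi\xi}\,e^{-2\pi\xi y}$. These are unit vectors in $L^2(0,\infty)$, and
$$\|\kappa_\xi-\kappa_\eta\|^2=\frac{2(\sqrt\xi-\sqrt\eta)^2}{\xi+\eta}\le\frac{2(\xi-\eta)^2}{(\xi+\eta)^2}.$$
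The $L^2(0,\infty)$-valued function $x\mapsto\Psi(x+i\,\cdot)$ has Fourier transform $\hat\psi(\xi)\kappa_\xi$ for $\xi>0$, and $0$ for $\xi<0$. Apply (4) to it. For $\xi,\eta>0$ the integrand is at most
$$2\,\frac{|\hat\psi(\xi)-\hat\psi(\eta)|^2}{(\xi-\eta)^2}+\frac{4|\hat\psi(\xi)|^2}{(\xi+\eta)^2}.$$
Elsewhere it equals the integrand defining $E$. Hence $4\pi^2\int|x||\Psi|^2dA\le2E+4I<\infty$. ∎

## 3. Three estimates

In this section $\Psi\in\mathcal A$ is nonzero and satisfies (3). Call $\Lambda\subset\mathbb U$ *$N$-sparse* if
$$\#\big(\Lambda\cap(J\times[a,2a])\big)\le N\,(1+|J|/a)$$
for every bounded interval $J$ and every $a>0$. If $\Lambda$ is $N$-sparse, so is $\Lambda-t$ for every real $t$.

**Lemma 4.** *If $\{\Psi_\lambda\}_{\lambda\in\Lambda}$ is Bessel, then $\Lambda$ is $N$-sparse for some $N$.*

*Proof.* Choose a neighbourhood $V$ of $i$ such that $|\langle\Psi_\nu,\Psi\rangle|\ge\|\Psi\|^2/2$ for $\nu\in V$. The Bessel inequality applied to $\Psi_\mu$ bounds $\#(\Lambda\cap\mu\cdot V)$ uniformly in $\mu\in\mathbb U$.

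The box $Q=[0,1]\times[1,2]$ is covered by finitely many left translates of $V$. So $\#(\Lambda\cap\mu\cdot Q)\le N$ for some $N$ and all $\mu$. Finally, $J\times[a,2a]$ is covered by at most $1+|J|/a$ sets $\mu\cdot Q$. ∎

**Lemma 5.** *Given $z_0\in\mathbb U$, $N$ and $\varepsilon>0$, there is a compact set $K\subset\mathbb U$ such that every $N$-sparse set $\Lambda$ satisfies*
$$\sum_{\lambda\in\Lambda\setminus K}|\Psi_\lambda(z_0)|^2\le\varepsilon.$$

*Proof.* Let $\Delta$ be the closed disc with centre $z_0$ and radius $r=\frac13\operatorname{Im}z_0$. By subharmonicity and (2),
$$|\Psi_\lambda(z_0)|^2\le\frac1{\pi r^2}\int_{\mathbb U}\mathbf 1_\Delta(\lambda\cdot z)|\Psi(z)|^2dA(z).$$
Fix $z=x+iy$. If $b+az\in\Delta$, then
$$2r/y\le a\le4r/y,\qquad|b-\operatorname{Re}z_0|\le r+4r|x|/y.$$
Thus at most $N(1+y+4|x|)\le5N(1+|z|)$ points $\lambda\in\Lambda$ satisfy $\lambda\cdot z\in\Delta$.

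For a compact set $Z\subset\mathbb U$, let $K=\Delta\cdot Z^{-1}$, with the inverse taken in the group. This set is compact. If $\lambda\notin K$ and $\lambda\cdot z\in\Delta$, then $z\notin Z$. Therefore
$$\sum_{\lambda\in\Lambda\setminus K}|\Psi_\lambda(z_0)|^2\le\frac{5N}{\pi r^2}\int_{\mathbb U\setminus Z}(1+|z|)|\Psi|^2dA.$$
By (3), this is at most $\varepsilon$ when $Z$ is large enough. ∎

Now put
$$u(z)=\frac{z-i}{z+i},\qquad\Theta(b+ia)=\big\|(u-u(b))\,\Psi_{b+ia}\big\|^2_{L^2(\mathbb U)}.$$
The function $\Theta$ is continuous on $\mathbb U$, and $|u(b)|=1$ for real $b$.

**Lemma 6.** *Let $\Lambda$ be $N$-sparse. For an integer $n\ge1$ put $R=2^n$ and $K_n=[-R,R]\times[1/R,R]$. Then*
$$\frac1R\int_R^{2R}\sum_{\lambda\in(\Lambda-t)\cap K_n}\Theta(\lambda)\,dt\le512\pi N\int_{\mathbb U}|z||\Psi|^2dA.$$

*Proof.* For $\zeta\in\mathbb U$ and real $b$,
$$u(b+\zeta)-u(b)=\frac{2i}{b+i}-\frac{2i}{b+\zeta+i}=\frac{2i\zeta}{(b+i)(b+\zeta+i)}.$$
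The first expression bounds $\int|u(b+\zeta)-u(b)|^2db$ by $16\pi$, and the second bounds it by $4\pi|\zeta|^2$. By (2),
$$\int_{\mathbb R}\Theta(b+ia)\,db\le16\pi\int_{\mathbb U}\min(1,a^2|z|^2)\,|\Psi|^2dA. \tag{5}$$

A point $b+ia\in\Lambda$ contributes to the average in the lemma only if $0\le b\le3R$ and $2^j\le a\le2^{j+1}$ for some $-n\le j<n$. For each such $j$ there are at most $N(1+3R2^{-j})\le4NR2^{-j}$ of these points. Each contributes at most $1/R$ times the right side of (5). So the average is at most
$$64\pi N\int_{\mathbb U}\sum_{j\in\mathbb Z}2^{-j}\min(1,4^{j+1}|z|^2)\,|\Psi|^2dA.$$
Split the sum according to whether $2^{j+1}|z|\le1$. This gives two geometric series, each at most $4|z|$. ∎

## 4. Proof of Theorem 1

Put $\Psi^l=B\psi^l$. By Lemma 3, each $\Psi^l$ satisfies (3).

To treat the generators together, let $X=\mathbb U\times\{1,\dots,L\}$ and $\Lambda=\bigcup_l\Lambda_l\times\{l\}$. For $\lambda=(b+ia,l)\in X$ write
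$$b_\lambda=b,\qquad\Psi_\lambda=\Psi^l_{b+ia},\qquad\Theta(\lambda)=\|(u-u(b_\lambda))\Psi_\lambda\|^2.$$
Real translations act on the first coordinate of $X$. We now write $K_n$ for $K_n\times\{1,\dots,L\}$.

Suppose that the synthesis operator $S:\ell^2(\Lambda)\to\mathcal A$ of $\{\Psi_\lambda\}_{\lambda\in\Lambda}$ is bounded and Fredholm. We show that $p=q$.

Let $P$ and $P'$ be the orthogonal projections onto $\ker S$ and $\ker S^*$. They have finite rank, and there is $\sigma>0$ such that
$$\|Sc\|\ge\sigma\|c-Pc\|,\qquad\|S^*F\|\ge\sigma\|F-P'F\| \tag{6}$$
for all $c\in\ell^2(\Lambda)$ and $F\in\mathcal A$.

**Step 1: a weak limit on which $\Theta$ is summable.** By Lemma 4, all the sets $\Lambda_l$ are $N$-sparse for some $N$. Sum the estimate of Lemma 6 over $l$. This gives a constant $M$ and numbers $t_n\in[2^n,2^{n+1}]$ such that the sets $\Lambda^{(n)}=\Lambda-t_n$ satisfy
$$\sum_{\lambda\in\Lambda^{(n)}\cap K_n}\Theta(\lambda)\le M. \tag{7}$$

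Partition $X$ into a locally finite family of relatively compact cells. By sparseness, the number of points of $\Lambda^{(n)}$ in any given cell is bounded in $n$. By a diagonal argument, pass to a subsequence along which, in each cell, this number is eventually constant and the points, suitably enumerated, converge in $X$. Let $\Gamma$ be the family of all the limits, listed with multiplicity. It has two properties.

(a) Every finite subfamily $\gamma_1,\dots,\gamma_m$ of $\Gamma$ is the limit of distinct points $\lambda^n_1,\dots,\lambda^n_m\in\Lambda^{(n)}$.

(b) For every compact $K\subset X$ and continuous $\varphi\ge0$ on $X$,
$$\limsup_n\sum_{\lambda\in\Lambda^{(n)}\cap K}\varphi(\lambda)\le\sum_{\gamma\in\Gamma}\varphi(\gamma).$$

The points $\lambda_k^n$ in (a) lie in $K_n$ for large $n$. So (7) and the continuity of $\Theta$ give
$$\sum_{\gamma\in\Gamma}\Theta(\gamma)\le M. \tag{8}$$

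**Step 2: $\{\Psi_\gamma\}_{\gamma\in\Gamma}$ is a Riesz sequence.** Take $\gamma_k$ and $\lambda^n_k$ as in (a), and let $c\in\mathbb C^m$. Let $c^n\in\ell^2(\Lambda)$ equal $c_k$ at $\lambda^n_k+t_n$ and vanish elsewhere. Then $\|c^n\|=\|c\|$. Since $t_n\to\infty$, we have $c^n\to0$ weakly, so $Pc^n\to0$ in norm. Translations are unitary, so
$$\|Sc^n\|=\Big\|\sum_kc_k\Psi_{\lambda_k^n}\Big\|\longrightarrow\Big\|\sum_kc_k\Psi_{\gamma_k}\Big\|.$$
By (6), the limit lies between $\sigma\|c\|$ and $\|S\|\|c\|$. Thus the synthesis operator $S_\Gamma:\ell^2(\Gamma)\to\mathcal A$ is bounded and bounded below.

**Step 3: $S_\Gamma$ is invertible.** Let $F$ be a finite linear combination of reproducing kernels of the components of $\mathcal A$. Such functions are dense in $\mathcal A$. There are finitely many points $z_k\in\mathbb U$ and a constant $C$ such that
$$|\langle F,G\rangle|^2\le C\sum_k|G(z_k)|^2\qquad(G\in\mathcal A).$$
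Given $\varepsilon>0$, Lemma 5 therefore provides a compact $K\subset X$ with
$$\sum_{\lambda\in\Lambda^{(n)}\setminus K}|\langle F,\Psi_\lambda\rangle|^2\le\varepsilon\qquad\text{for all }n.$$

The translates $F^n=F(\cdot-t_n)$ tend weakly to $0$, so $P'F^n\to0$ in norm. By (6) and (b),
$$\sigma^2\|F\|^2\le\limsup_n\|S^*F^n\|^2=\limsup_n\sum_{\lambda\in\Lambda^{(n)}}|\langle F,\Psi_\lambda\rangle|^2\le\|S_\Gamma^*F\|^2+\varepsilon.$$
Let $\varepsilon\to0$. By density, $\|S_\Gamma^*F\|\ge\sigma\|F\|$ for all $F\in\mathcal A$. Together with Step 2, this shows that $S_\Gamma$ is invertible.

**Step 4: the index.** Let $\Pi$ be the orthogonal projection of $L^2(\mathbb U,\mathbb C^{p+q})$ onto $\mathcal A$, and define $T$ on $\mathcal A$ by $TF=\Pi(uF)$.

On a component $A^2$, the operator $T$ is multiplication by $u$, which is injective. Its range is $\{F:F(i)=0\}$, because $u$ has a simple zero at $i$ and $1/u$ is bounded outside any neighbourhood of $i$. So its index there is $-1$. On a component $\overline{A^2}$, the operator $T$ is the adjoint of multiplication by $\bar u$, so its index there is $+1$. Hence
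$$\operatorname{ind}T=q-p.$$

Let $D$ be the diagonal unitary operator on $\ell^2(\Gamma)$ with entries $u(b_\gamma)$. The operator $TS_\Gamma-S_\Gamma D$ sends the basis vector indexed by $\gamma$ to
$$\Pi\big[(u-u(b_\gamma))\Psi_\gamma\big],$$
whose squared norm is at most $\Theta(\gamma)$. By (8), $TS_\Gamma-S_\Gamma D$ is Hilbert–Schmidt. Thus $T$ is a compact perturbation of the invertible operator $S_\Gamma DS_\Gamma^{-1}$. It follows that $\operatorname{ind}T=0$, that is, $p=q$. ∎

## 5. Two consequences

For lattices, condition (1) can be replaced by continuity and mild decay of $\hat\psi$.

**Corollary 7.** *Let $\alpha>1$, $\beta>0$ and $\psi\in H^2$. Suppose that $\hat\psi$ is continuous on $(0,\infty)$ and that, for some $\varepsilon>0$, the series*
$$\sum_{j\in\mathbb Z}(1+\alpha^j\xi)^{1+\varepsilon}|\hat\psi(\alpha^j\xi)|^2 \tag{9}$$
*converges uniformly for $\xi\in[1,\alpha]$. Then the functions $\psi_{j,k}(t)=\alpha^{j/2}\psi(\alpha^jt-\beta k)$, $j,k\in\mathbb Z$, do not form a Riesz basis of $H^2$.*

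The condition on (9) holds, for example, if $|\hat\psi(\xi)|\le C\min(\xi^\varepsilon,\xi^{-1/2-\varepsilon})$.

*Proof.* For $h\in H^2$, let $\mathcal N(h)^2$ be the essential supremum on $[1,\alpha]$ of (9) with $h$ in place of $\psi$. Let $f\in H^2$. Periodization, Parseval's identity and the Cauchy–Schwarz inequality give
$$\begin{aligned}\sum_k|\langle f,h_{j,k}\rangle|^2&=\frac{\alpha^j}\beta\int_0^{1/\beta}\Big|\sum_{m\in\mathbb Z}\hat f\big(\alpha^j(\eta+m/\beta)\big)\overline{\hat h(\eta+m/\beta)}\Big|^2d\eta\\&\le C_{\beta,\varepsilon}\int_0^\infty\alpha^j|\hat f(\alpha^j\eta)|^2(1+\eta)^{1+\varepsilon}|\hat h(\eta)|^2d\eta.\end{aligned}$$
Summing over $j$ shows that the synthesis operator of $\{h_{j,k}\}$ has norm at most $C\mathcal N(h)$.

Since (9) converges uniformly, cutting off and then mollifying $\hat\psi$ produces $h$ with $\hat h\in C_c^\infty(0,\infty)$ and $\mathcal N(\psi-h)$ arbitrarily small. Invertibility is an open condition. So if $\psi$ generated a Riesz basis, some Schwartz function $h$ would too, contradicting Theorem 1. ∎

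Next let $\mathbf A_n=\{F\in L^2(\mathbb U):\bar\partial^{\,n}F=0\}$ be the poly-Bergman spaces. Let $A_{(k)}=\mathbf A_{k+1}\ominus\mathbf A_k$, $k\geq0$, be the true poly-Bergman spaces.

**Corollary 8.** *Let $E$ be a finite nonempty set of nonnegative integers. Then $\bigoplus_{k\in E}A_{(k)}$ has no Riesz basis of normalized reproducing kernels. In particular, no sequence is both sampling and interpolating for $A_{(k)}$, or for $\mathbf A_n$ with $n\ge1$.*

*Proof.* Define $\Phi^k\in H^2$ by $\widehat{\Phi^k}(\xi)=\sqrt{4\pi\xi}\,e^{-2\pi\xi}L_k(4\pi\xi)$ for $\xi>0$, where $L_k$ is the Laguerre polynomial. Abreu [1, Theorem 1], building on Vasilevski [13], proved that the map sending $f$ to the function $z\mapsto y^{-1}\langle f,\Phi^k_z\rangle$ is unitary from $H^2$ onto $A_{(k)}$.

Take the direct sum of these maps over $k\in E$. The normalized reproducing kernel at $z$ then corresponds to $\Phi_z/\|\Phi\|$, where $\Phi=(\Phi^k)_{k\in E}\in\mathcal H_{|E|,0}$. Each $\Phi^k$ is a linear combination of the functions $(t+i)^{-j-3/2}$, $0\le j\le k$. So (1) holds and Theorem 1 applies. ∎

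## 6. Proof of Theorem 2

We construct a multiresolution analysis of $H^2$ with a continuous low-pass filter. The filter equals $1$ just to the right of $0$. From the left it tends to $1$ so slowly that the scaling function has no negative frequencies. The construction is inspired by the probabilistic treatment of continuous filters in [6].

**Step 1: parameters.** Put $\delta_n=\sup_{|t|\ge2^n}w(t)/|t|$, so that $\delta_n$ decreases to $0$. Choose integers $2=n_0<n_1<\cdots$ with strictly increasing gaps $\ell_i=n_{i+1}-n_i$ and with $\delta_{n_i}\le2^{-i}$ for $i\ge1$. Set $\theta_0=\theta_1=\pi/2$, and $\theta_n=\ell_i^{-1/2}$ for $n_i\le n<n_{i+1}$. Then $\theta_n$ is nonincreasing, tends to $0$, and
$$\sum_n\theta_n^2=\infty,\qquad\sum_n\delta_n\theta_n^2<\infty. \tag{10}$$

Define $\theta:(0,1]\to(0,\pi/2]$ by $\theta(2^{-n})=\theta_n$, with $\theta$ affine on each interval $I_n=[2^{-n-1},2^{-n}]$. Write $c(x)=\cos\theta(x)$ and $s(x)=\sin\theta(x)$. By monotonicity of $\theta$ and the first part of (10),
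$$\prod_{k=0}^\infty c(2^{-k}x)=0\qquad(0<x\le1). \tag{11}$$

For $k\ge0$ put
$$v_k(x)=s(2^{-k}x)\prod_{j=0}^{k-1}c(2^{-j}x).$$
The sum $\sum_kv_k(x)^2$ telescopes, and it equals $1$ by (11). So $v(x)=(v_k(x))_{k\ge0}$ is a unit vector in $\ell^2$, and
$$v(x)=\big(s(x),\ c(x)\,v(x/2)\big). \tag{12}$$
Let $e_0,e_1,\dots$ be the standard basis of $\ell^2$. For $x\in[1/2,1]$ we have $v(x)=e_0$.

**Step 2: the wavelet.** Define $\phi\in H^2$ by
$$\hat\phi(2^k-x)=v_k(x)\qquad(k\ge0,\ 0<x<1),$$
and $\hat\phi=0$ elsewhere. Then $\sum_{n\in\mathbb Z}|\hat\phi(\xi+n)|^2=1$ a.e., and $\hat\phi=1$ on $(0,1/2)$.

Define a $1$-periodic function $m$ by
$$m\big(\tfrac12-\tfrac x2\big)=s(x),\qquad m\big(1-\tfrac x2\big)=c(x)\qquad(0<x\le1).$$
Then $m(\xi)^2+m(\xi+\frac12)^2=1$. We claim that $\hat\phi(2\xi)=m(\xi)\hat\phi(\xi)$ a.e. Up to a null set, both sides vanish except in the following two cases, where $0<x<1$.

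* If $\xi=\frac12-\frac x2$, both sides equal $s(x)$.
* If $\xi=2^k-\frac x2$ with $k\ge0$, the claim reads $v_{k+1}(x)=c(x)v_k(x/2)$, which is (12).

Let $V_j$ be the closed span of $\{\phi(2^jt-k)\}_{k\in\mathbb Z}$, and define $\psi$ by
$$\hat\psi(\xi)=e^{\pi i\xi}g(\xi),\qquad g(\xi)=m\big(\tfrac\xi2+\tfrac12\big)\,\hat\phi\big(\tfrac\xi2\big).$$
The integer translates of $\phi$ are orthonormal and $\phi$ satisfies the refinement equation above. These two facts have the following standard consequences [9, Chapter 2]: $V_j\subset V_{j+1}$, $\bigcap_jV_j=\{0\}$, and the integer translates of $\psi$ form an orthonormal basis of $V_1\ominus V_0$.

Each $V_j$ lies in $H^2$. The function $\hat\phi$ equals $1$ on $(0,1/2)$ and vanishes on the other integer translates of that interval. Hence $V_j$ contains every $f\in L^2$ with $\hat f$ supported in $[0,2^{j-1}]$. So $\bigcup_jV_j$ is dense in $H^2$, and $\psi$ is an orthonormal wavelet of $H^2$.

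**Step 3: continuity.** From the definitions, $g$ vanishes a.e. outside $\bigcup_{k\ge0}[2^k-1,2^k]$, and for $0<x<1$,
$$\big(g(2^k-x)\big)_{k\ge0}=G(x):=\big(c(x),\ s(x)\,v(x/2)\big). \tag{13}$$

Since $v$ takes unit values, (12) gives
$$\|v(x)-v(x')\|\le|\theta(x)-\theta(x')|+c(x)\,\|v(x/2)-v(x'/2)\|.$$
In the same way,
$$\|G(x)-G(x')\|\le|\theta(x)-\theta(x')|+\|v(x/2)-v(x'/2)\|.$$
Iterate the first inequality and insert it in the second. The remainder tends to $0$ by (11). For $x,x'\in I_n$ we obtain
$$\begin{aligned}\|G(x)-G(x')\|&\le\sum_{k\ge0}|\theta(2^{-k}x)-\theta(2^{-k}x')|\\&=2^{n+1}|x-x'|\sum_{k\ge0}(\theta_{n+k}-\theta_{n+k+1})=2^{n+1}\theta_n|x-x'|.\end{aligned} \tag{14}$$
Also,
$$\|G(x)-e_0\|=|e^{i\theta(x)}-1|\le\theta(x). \tag{15}$$

Thus $G$ extends to a continuous path on $[0,1]$ with $G(0)=e_0$ and $G(1)=e_1$. Any continuous path with these endpoints defines, through (13), a continuous function on $\mathbb R$. Indeed, the pieces on $[0,1]$ and $[1,2]$ both take the value $1$ at $\xi=1$, and all other endpoint values are $0$. Hence $\hat\psi$ is continuous, after a change on a null set.

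**Step 4: decay.** For $N\ge0$, let $G_N$ equal $G$ on $[2^{-N},1]$ and be affine on $[0,2^{-N}]$, with $G_N(0)=e_0$. Let $g_N$ be the function on $\mathbb R$ corresponding to $G_N$ through (13). It is continuous and locally Lipschitz. By (14) and (15),
$$\|g-g_N\|_2^2\le4\cdot2^{-N}\theta_N^2,\qquad\|g_N'\|_2^2=\int_0^1\|G_N'\|^2dx\le2\sum_{n=0}^N2^n\theta_n^2.$$

Let $h$ be the inverse Fourier transform of $g$, so that $\psi(t)=h(t+\frac12)$. By Plancherel's theorem,
$$\int_{|t|\ge2^{N+1}}|\psi|^2\le\int_{|t|\ge2^N}|h|^2\le2\|g-g_N\|_2^2+\frac{2\|g_N'\|_2^2}{(2\pi2^N)^2}\le9\cdot4^{-N}\sum_{n=0}^N2^n\theta_n^2.$$
For $2^{N+1}\le|t|<2^{N+2}$ we have $w(t)\le2^{N+2}\delta_N$. Since $\delta_N$ is nonincreasing,
$$\int_{|t|\ge2}w|\psi|^2\le36\sum_{N\ge0}\delta_N\sum_{n=0}^N2^{n-N}\theta_n^2\le72\sum_{n\ge0}\delta_n\theta_n^2,$$
which is finite by (10). The integral over $|t|<2$ is finite because $w$ is locally bounded. ∎
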